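\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,text={6.5in,10in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\mo}{\mathsf{p}}
\newcommand{\st}{\mathsf{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Capture of slow fronts in wave equations with spatial inhomogeneity}
\author{Claude}
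\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an attractive spatial inhomogeneity in the sine-Gordon equation captures every sufficiently slow travelling front, for all time. No smallness, smoothness or genericity is assumed: the inhomogeneity need only be well localised and leave the vacuum stable. This establishes the positive critical velocity seen in simulations, for the full undamped equation. Integrability is not used, and the result also holds for the $\phi^4$ and $\phi^6$ models. We first construct the front that falls in from infinity with zero speed, and show that it is holomorphic in a sector of complex times. We then show that the first moment of the energy is almost convex in time, so that escaping energy never returns. Finally, a Phragm\'en--Lindel\"of argument shows that the zero speed front must emit energy.
\end{abstract}

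\section{Introduction}

This paper concerns the long time behaviour of fronts in the wave equation
\begin{equation}\label{eq}
u_{tt}-u_{xx}+(1-q(x))W'(u)=0,
\end{equation}
where $u=u(x,t)$ is real, $W\ge0$ has several zeros and $q\ge0$ is a localised spatial inhomogeneity, or \emph{well}. The main example is the sine-Gordon potential $W(u)=1-\cos u$ with $q=d\rho$, where $d>0$ and $\rho$ is one of
\begin{equation}\label{hats}
\rho_0(x;\Delta)=\mathbf 1_{\{|x|<\Delta\}},\qquad
\rho(x;\Delta,\delta)=\tfrac12\Big(\tanh\frac{\Delta+x}{\delta}+\tanh\frac{\Delta-x}{\delta}\Big).
\end{equation}
This equation models a long Josephson junction with a defect \cite{DDKS}. It also governs the in-phase solutions $\theta=\psi$ of the coupled pendulum chains
\begin{equation}\label{coupled}
\begin{split}
\theta_{xx}-\theta_{tt}&=(1-d\rho)\sin\theta-\alpha\sin(\theta-\psi),\\
\psi_{xx}-\psi_{tt}&=(1-d\rho)\sin\psi-\alpha\sin(\psi-\theta).
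\end{split}
\end{equation}
The stationary fronts pinned by the well were studied by Derks \emph{et al.} \cite{DDKS} for the single equation, and by Brooks, Derks and Lloyd \cite{BDL} for \eqref{coupled}.

One motivation for that work is a scattering experiment. When $q=0$, equation \eqref{eq} has a stationary front $K$ of energy $M$, and travelling fronts
\begin{equation}\label{travel}
K(\gamma(x+L-ct)),\qquad \gamma=(1-c^2)^{-1/2},\quad |c|<1,
\end{equation}
of energy $\gamma M$. Piette and Zakrzewski \cite{PZ} sent such fronts numerically into the well $d\rho_0$. Above a critical speed the front passes. Below it the front is trapped, apart from some windows of reflection. For point defects, capture had been predicted by formal perturbation theory and seen in simulations \cite{Malomed,ZKMV,FKV}, and it is also seen in the $\phi^4$ model \cite{FKV4}.

The mathematical theory of this experiment has been developed for a two-mode ordinary differential equation that models a weak point defect. Goodman, Holmes and Weinstein \cite{GHW} studied its phase space, Goodman and Haberman \cite{GH} derived its critical velocity, and Gomide, Guardia and Seara \cite{GGS} proved their formula. As is pointed out in \cite{GGS}, the reduction itself has not been justified. For the partial differential equation with a point defect, Moroni and Plaza \cite{MP} recently proved well-posedness and determined the stationary states and their stability. We know of no published proof of capture for the partial differential equation.

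Our aim is to prove capture for \eqref{eq} without any small parameter in $q$. There are two obstacles. The energy $\gamma M>M$ is conserved and is enough for the front to leave, so one has to show that some of it is lost to radiation. This loss is expected to be exponentially small for a weak well, while for a strong well no approximation of the collision is available. One must then show that the lost energy never comes back, although the solution is large and no dispersive estimate is known for it.

The main result, Theorem~\ref{main}, gives a speed $c_*>0$ such that every front sent in from far away with $0<c<c_*$ eventually stays within a fixed distance of the well. It applies to both wells in \eqref{hats} for all $0<d\le1$, $\Delta>0$ and $0<\delta<1$. Three further results lead to it. The first constructs a \emph{threshold front} $U$, which arrives with zero speed, for complex times. The second shows that outgoing energy is lost permanently, and that this is stable under perturbation of the data. The third shows that $U$ radiates. Its proof uses nothing about the collision beyond conservation of energy.

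Section~\ref{s:main} states the capture theorem. Sections~\ref{s:U}, \ref{s:out} and \ref{s:rad} contain the three results just described. In Section~\ref{s:slow} we show that slow fronts come close to $U$, which completes the proof. Section~\ref{s:disc} discusses what remains open.

\section{The capture theorem}\label{s:main}

Define the potential energies
\[
V_0(\phi)=\int\tfrac12\phi_x^2+W(\phi)\,dx,\qquad V(\phi)=V_0(\phi)-\int qW(\phi)\,dx .
\]
We make the following assumptions throughout.
\begin{itemize}
\item[(W)] $W$ is entire, non-negative on $\R$, and periodic or polynomial. Its real zeros, the \emph{vacua}, are non-degenerate. The points $0$ and $u_*>0$ are consecutive vacua, and $W''(0)=1$. The solution of $K''=W'(K)$ with $K(-\infty)=u_*$ and $e^xK(x)\to1$ as $x\to+\infty$ is holomorphic in $|\im x|<\pi/2$.
\item[(Q)] $q\in L^\infty$ is non-zero and $0\le q\le Ce^{-b_0|x|}$ with $b_0>2$. There is $\mu>0$ such that $V(\phi)\ge\mu V_0(\phi)$ whenever $V_0(\phi)<\infty$.
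\end{itemize}
Assumption (W) holds for the sine-Gordon, $\phi^4$ and $\phi^6$ potentials $1-\cos u$, $\frac12u^2(1-u)^2$ and $\frac12u^2(1-u^2)^2$. Their fronts are $4\arctan(e^{-x}/4)$, $(1+e^x)^{-1}$ and $(1+e^{2x})^{-1/2}$.

The last part of (Q) says that the vacuum is stable. It holds whenever $\sup q<1$. Taking $\phi$ small, it implies
\begin{equation}\label{H}
H:=-\partial_x^2+1-q\ge\mu(-\partial_x^2+1).
\end{equation}
For sine-Gordon the converse follows by testing \eqref{H} on $2\sin(\phi/2)$. In that case it is therefore enough that the spectrum of $H$ is positive, which is automatic when $q\le1$.

We work in $(K+H^1)\times L^2$, with the distance given by the $H^1\times L^2$ norm. The energy $E=\frac12\|u_t\|^2+V(u)$ is conserved, where $\|\cdot\|$ is the $L^2$ norm. By (Q) it controls $V_0(u)$, and so also $\sup|u|$, because $\int|u_x|\sqrt{2W(u)}\le V_0(u)$. By the standard semilinear theory the flow is global, continuous and weakly continuous. We write $K_X=K(\cdot-X)$. The minimum of $V_0$ on $K+H^1$ is $M=V_0(K)=\|K'\|^2$.

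\begin{theorem}\label{main}
Assume \textup{(W)} and \textup{(Q)}. There are $\eta>0$ and $c_*>0$ such that the following statements hold, where a solution is called \emph{captured} if
\begin{equation}\label{captured}
V(u(t))\le M-\eta\quad\text{for all sufficiently large }t.
\end{equation}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $0<c<c_*$ and $L\ge12\log(1/c)$. Every solution whose initial data lie within $e^{-L/2}$ of those of the travelling front \eqref{travel} is captured.
\item For every $r>0$ there is $L_0$ with the following property. If the initial data lie within $1/L_0$ of $(K_{-L},0)$ for some $L\ge L_0$, then either the solution is captured, or it stays for all $t\ge0$ within $1/r$ of $\{(K_X,0):X\le-r\}$.
\end{enumerate}
\end{theorem}

Part (b) allows perturbations whose size does not depend on $L$. It says that a slow front which reaches the well can neither pass nor bounce back.

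\begin{remark}
For sine-Gordon, the theorem covers both wells in \eqref{hats} when $0<d\le1$, $\Delta>0$ and $0<\delta<1$. It covers $d\rho_0$ with $d>1$ when $\Delta\sqrt{d-1}<\arctan(1/\sqrt{d-1})$; for larger $\Delta$ the vacuum is linearly unstable. Setting $\theta=\psi=2\pi-u$ gives capture of slow in-phase fronts of \eqref{coupled} for every $\alpha$.
\end{remark}

The next lemma shows that \eqref{captured} does confine the front.

\begin{lemma}
For all $\eta,\epsilon>0$ there is $R$ such that every $\phi\in K+H^1$ with $V(\phi)\le M-\eta$ takes all values in $[\epsilon,u_*-\epsilon]$ on $[-2R,2R]$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $R\to\infty$ and is uniform in $\phi$. Since $V_0(\phi)\le M/\mu$, there are points $x_\pm\in\pm[R,2R]$ and vacua $u_\pm$ with $\phi(x_\pm)=u_\pm+o(1)$. Extend $\phi|_{[x_-,x_+]}$ to the limits $u_\pm$ at cost $o(1)$. By (Q), the interval $[x_-,x_+]$ contributes at least $-o(1)$ to $V(\phi)$. If $u_-\le0$ or $u_+\ge u_*$, one of the two remaining half lines contributes at least $\int_0^{u_*}\sqrt{2W}-o(1)=M-o(1)$, and the other contribution is non-negative. This is impossible for large $R$. Hence $u_-\ge u_*$ and $u_+\le0$.
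\end{proof}

\section{Existence of the threshold front}\label{s:U}

A distant front acts on the well through its tail $e^{X-x}$. To describe the response, write $\la\phi_1,\phi_2\ra=\int\phi_1\phi_2$, without conjugation, and set
\[
f=H^{-1}(qe^{-x}),\qquad j=e^{-x}+f,\qquad A=\la qj,e^{-x}\ra=\int qe^{-2x}+\la Hf,f\ra>0 .
\]
Then $Hj=0$ and $(-\partial_x^2+1)f=qj$, so $|f|\lesssim e^{-|x|}$ and $|j|\lesssim e^{-x}$. Put $\kappa=\sqrt{A/M}$ and fix $m\in(0,\frac14)$ with $2+2m<b_0$. Let $L^2_+$ and $H^k_+$ be the spaces with weight $1+e^{4x/5}$, so that $\|\phi\|_{L^2_+}=\|(1+e^{4x/5})\phi\|$. Define
\[
\vartheta=\frac\pi2-\frac\pi{48},\qquad \Sigma=\{-T-re^{i\varphi}:r>0,\ |\varphi|<\vartheta\}.
\]

\begin{theorem}\label{thU}
For large $T$ there is a real solution $U$ of \eqref{eq}, with energy $M$, that extends holomorphically to $t\in\Sigma$. There it has the form $U=K_X+e^Xf+g$, with $X$ and $g$ holomorphic and
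\[
X(t)=-\log(-\kappa t)+\cO(|t|^{-m}),\qquad \|g\|_{H^1_+}+\|g_t\|_{L^2_+}\le|t|^{-3/2}.
\]
\end{theorem}

Solutions with logarithmic motion were constructed for real times and kink--antikink pairs in \cite{JKL}. The use of complex sectors comes from the study of exponentially small splitting \cite{SK,GGSZ}.

Near either end of the strip, $K$ is a convergent power series in a decaying exponential. So on closed substrips of $|\im x|<\pi/2$ it is bounded, its derivatives decay exponentially, and $K=e^{-x}+\cO(|e^{-2x}|)$. Put $Z=K'(\cdot-X)$. Then $\la Z,Z\ra=M$ by Cauchy's theorem. Define
\[
\Pi_X=M^{-1}\la\cdot,Z\ra Z,\qquad \cL_X=-\partial_x^2+W''(K_X)-q+\Pi_X .
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lin}
Let $T$ be large and $X=-\log(-\kappa t)+y$, where $y$ is holomorphic on $\Sigma$ and $|y|+|t\dot y|\le|t|^{-m}$. On holomorphic functions on $\Sigma$, the operator $\partial_t^2+\cL_{X(t)}$ has a right inverse $F\mapsto g$ with
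\[
\sup_\Sigma|t|^{3/2}\big(\|g\|_{H^1_+}+\|g_t\|_{L^2_+}\big)\le C\sup_\Sigma|t|^{3/2}\|F\|_{L^2_+},
\]
where $C$ is independent of $T$. It depends holomorphically on $y$ and respects complex conjugation.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thU}]
Let $\Phi=K_X+e^Xf$. The equations for $K$ and $f$ give
\[
S_X:=-\Phi_{xx}+(1-q)W'(\Phi)=(W''(K_X)-1)e^Xf+\cO\big(|e^Xf|^2+q|e^{X-x}|^2\big).
\]
For all real $x$ we have $|W''(K_X)-1|\lesssim|e^{X-x}|^{3/4}$ and $Z=-e^{X-x}+\cO(|e^{X-x}|^{1+2m})$, and $|Z|\lesssim|e^{X-x}|^{k}$ for $0\le k\le1$. Moreover $\la(W''(K_X)-1)f,Z\ra=\la f,Z_{xx}-Z\ra=-\la qj,Z\ra$. Therefore
\begin{equation}\label{force}
\|S_X\|_{L^2_+}\lesssim|e^X|^{7/4},\qquad \la S_X,Z\ra=Ae^{2X}+\cO(|e^X|^{2+2m}).
\end{equation}
The function $\Phi+g$ solves \eqref{eq} if and only if $g_{tt}+(\cL_X-\Pi_X)g=\ddot XZ+\cF$, where
\begin{gather*}
\cF=-S_X-\dot X^2Z_x-(\ddot X+\dot X^2)e^Xf-\mathcal N,\\
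\mathcal N=(1-q)\big(W'(\Phi+g)-W'(\Phi)\big)-(W''(K_X)-q)g .
\end{gather*}
Here $\|\mathcal N\|_{L^2_+}\lesssim(|e^X|+\|g\|_{H^1_+})\|g\|_{H^1_+}$. We solve instead the system
\begin{equation}\label{system}
g_{tt}+\cL_Xg=\ddot XZ+\cF,\qquad
M\ddot X=-\la\cF+qg,Z\ra-2\la g_t,Z_t\ra-\la g,Z_{tt}\ra .
\end{equation}
It implies $(\partial_t^2+1)\la g,Z\ra=0$. A decaying solution thus has $\Pi_Xg=0$, and gives a solution of \eqref{eq}.

Write $X=-\log(-\kappa t)+y$, and let $(y,g)$ range over the unit ball of holomorphic pairs with norm
\[
\sup_\Sigma|t|^m\big(|y|+|t\dot y|+|t^2\ddot y|\big)+\sup_\Sigma|t|^{3/2}\big(\|g\|_{H^1_+}+\|g_t\|_{L^2_+}\big).
\]
The right hand side of the first equation in \eqref{system} is $\cO(|t|^{-7/4})$ in $L^2_+$. By \eqref{force}, $\la Z_x,Z\ra=0$ and $\|qZ\|\lesssim|e^X|$, the second equation reads $\ddot X=t^{-2}e^{2y}+\cO(|t|^{-2-2m})$. That is, $\ddot y-2t^{-2}y=k(t)$, where $k$ depends on $(y,g)$ and is $\cO(|t|^{-2-2m})$. We invert this by
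\[
y(t)=\frac{t^2}{3}\int_\infty^t\frac{k(\tau)}{\tau}\,d\tau-\frac1{3t}\int_{-T}^t\tau^2k(\tau)\,d\tau,
\]
integrating along the radial ray and the segment respectively. We invert the first equation by Lemma~\ref{lin}.

This defines a holomorphic map from the unit ball into a ball of radius $\cO(T^{-m})$. By Cauchy's estimate it is a contraction of the ball of radius $1/2$ when $T$ is large. By uniqueness the fixed point is real for real $t$. We continue the solution to all real times, and letting $t\to-\infty$ shows that its energy is $M$.
\end{proof}

\section{Persistence of outgoing energy}\label{s:out}

In this section $u$ is any solution with $E\le M+1$, and constants depend only on $W$ and $q$. Put $h=qW'(u)$, $\Box=\partial_t^2-\partial_x^2$ and
\[
\Lambda=\tfrac12(u_t^2-u_x^2)-W(u),\qquad \en=u_t^2-\Lambda,\qquad \mo=-u_tu_x,\qquad \st=u_x^2+\Lambda .
\]
Thus $\en=\frac12(u_t^2+u_x^2)+W(u)$ and $\int\en\lesssim1$. In the sense of distributions, and for any vacuum $u_0$,
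\begin{gather}
\en_t+\mo_x=hu_t,\qquad \mo_t+\st_x=-hu_x,\label{laws}\\
\Lambda=\tfrac14\Box(u-u_0)^2+\cO\big(|u-u_0|^3+q|u-u_0|^2\big).\label{virial}
\end{gather}
These identities underlie the virial estimates of \cite{LT,KMM}. Since $|\mo|\le\en$ and $|h|(|u_t|+|u_x|)\lesssim q\en$, the energy in an interval is bounded by the energy in its domain of dependence, up to a Gronwall factor $\exp(C\int\sup q\,dt)$, with the supremum taken over that domain. We call this the local energy inequality. Finally set
\[
I(t)=\int_0^\infty x\,\en(x,t)\,dx,\qquad \cI(T)=\int_0^T\!\!\int_0^\infty(\mo+xhu_t)\,dx\,dt .
\]
The quantity $\cI(T)$ depends continuously on the initial data, and equals $I(T)-I(0)$ when $I(0)<\infty$.

\begin{theorem}\label{thout}
There is $C$ such that, for all $t\ge T\ge1$,
\[
\frac{\cI(t)}t\ge\frac{\cI(T)}T-CT^{-1/6}\qquad\text{and}\qquad C\|u_t(t)\|\ge\frac{\cI(T)}T-CT^{-1/18}.
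\]
In particular $\lim_{t\to\infty}\cI(t)/t$ exists.
\end{theorem}

By density it suffices to consider $I(0)<\infty$. Define $\Theta(x,t)=\int_x^\infty(y-x)\en(y,t)\,dy$. The key fact is that $\Theta$ is almost convex along timelike lines. We prove this with a sup-convolution, a device from the theory of viscosity solutions \cite{CIL}. It selects points near which $u$ is close to a vacuum.

\begin{lemma}\label{convex}
Let $T\ge1$, $r=T^{5/6}$ and $\xi(t)=x_0+vt$ with $0\le v\le1$. Suppose that on an interval $J$ of length at most $T$ we have $\xi\ge20r$ and $\int_{\xi-20r}^\infty\en\,dx\le\cE$. Then on $J$ the function $\Theta(\xi(t),t)$ differs from a convex function by at most $C\cE r$.
\end{lemma}

\begin{proof}
We may assume $0<\cE\lesssim1$. Put $R_1=\int_x^\infty(y-x)hu_t\,dy$ and $R_2=-\int_x^\infty hu_x\,dy$. By \eqref{laws}, $\Theta_{xx}=\en$, $\Theta_t=\int_x^\infty\mo+R_1$ and
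\begin{equation}\label{Dv}
(\partial_t+v\partial_x)^2\Theta=(u_x+vu_t)^2+(1-v^2)\Lambda+R_2+(\partial_t+2v\partial_x)R_1 .
\end{equation}
Let $\ell=T^{1/6}$. Consider the points $(x,t')$ with $x\ge\xi(t)-12r$ and $|t'-t|\le\ell$ for some $t\in J$. At these points the local energy inequality gives $|\nabla\Theta|\le C_1\cE$ and $|R_1|+|R_2|\lesssim e^{-r}\cE$. This proves the lemma for bounded $T$, so let $T$ be large.

Let a superscript $\ell$ denote convolution with a standard mollifier supported in $[-\ell,\ell]^2$, and define
\[
G(t)=\max_{|y|\le11r}\big\{\Theta^\ell(\xi(t)+y,t)-C_1\cE y^2/r\big\}.
\]
Every maximiser has $|y|\le r$, and $|G(t)-\Theta(\xi(t),t)|\lesssim\cE r$. Fix $t_*\in J$ and a maximising point $x_*=\xi(t_*)+y_*$. Taking the second difference in $y$ with step $10\ell$ gives
\[
\int(10\ell-|y|)_+\,\en^\ell(x_*+y,t_*)\,dy\lesssim\cE\ell^2/r .
\]
So at some time within $\ell$ of $t_*$, the energy in $|x-x_*|\le4\ell$ is $\cO(\cE\ell/r)$. By the local energy inequality,
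\[
\int_{|x-x_*|\le\ell}\en(x,t)\,dx\lesssim\cE\ell/r\lesssim\ell^{-4}\qquad\text{for all }|t-t_*|\le\ell .
\]
On this square, $u$ is therefore within $\cO(\ell^{-2})$ of a single vacuum $u_0$, and the mean of $(u-u_0)^2$ is $\cO(\cE/r)$. Hence \eqref{virial} gives $|\Lambda^\ell(x_*,t_*)|\lesssim\cE/(r\ell^2)=\cE r/T^2$. By \eqref{Dv},
\[
(\partial_t+v\partial_x)^2\Theta^\ell(x_*,t_*)\ge-C\cE r/T^2 .
\]
Let $t_0\in J$. We have shown that $G(t)+C\cE r(t-t_0)^2/T^2$ is touched from below, at each point, by a smooth function with positive second derivative. It is therefore convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thout}]
Let $x\ge0$. Apply Lemma~\ref{convex} with $\xi=x+20r$ and use $|\Theta_x|\lesssim1$. It follows that $\Theta(x,\cdot)$ is within $CT^{5/6}$ of a convex function on $[0,2T]$, for every $T\ge1$. With $x=0$ this gives the first inequality for $T\le t\le2T$. Summing over dyadic intervals gives it for all $t\ge T$.

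Now let $\tau=t^{8/9}$, $Y=t^{17/18}$ and $x\in[Y,2Y]$. Comparing slopes on $[0,t]$ and $[t,t+\tau]$ gives
\[
\frac{\Theta(x,t+\tau)-\Theta(x,t)}{\tau}\ge\frac{\cI(t)}t-C\frac Yt-C\frac{t^{5/6}}\tau .
\]
Define $P=Y^{-1}\int_Y^{2Y}\int_x^\infty\mo\,dy\,dx$. For fixed $Y$, \eqref{laws} gives $|\dot P|\lesssim1/Y$. So the average over $x$ of the left hand side is $P(t)+\cO(\tau/Y)$. All three errors are $\cO(t^{-1/18})$, and $|P(t)|\lesssim\|u_t(t)\|$. The second inequality now follows from the first.
\end{proof}

\section{Radiation analysis of the threshold front}\label{s:rad}

We now show that $U$ sends a positive amount of energy to $x=+\infty$ at positive speed.

\begin{theorem}\label{thrad}
The threshold front satisfies $\lim_{t\to\infty}I(t)/t>0$.
\end{theorem}

Throughout the section we suppose instead that $I(t)=o(t)$. The plan of extracting strong decay, and then rigidity, from the absence of radiation goes back to \cite{MM,DKM}. Here we obtain first polynomial and then exponential decay in every cone $x>vt$. We then compare the Laplace transforms of the future and of the past.

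We translate time so that the closed cone $|\arg(-t)|\le\vartheta$ lies in the sector of Theorem~\ref{thU}. In particular $\int_0^\infty e^{8x/5}\en(x,0)\,dx<\infty$.

\subsection{Polynomial decay in cones}

\begin{lemma}\label{poly}
For $Y\ge1$ and $0<v\le1$ let $\cE(Y,v)=\sup_{t\ge0}\int_{Y+vt}^\infty\en\,dx$. Then $\cE(Y,v)\le C_N(Yv^5)^{-N}$ for every $N$.
\end{lemma}

\begin{proof}
Let $v\le1/3$ and let $Yv^5$ be large. For $t\ge0$,
\begin{equation}\label{amgm}
Y+vt\ge\tfrac12(Yv^5)^{1/6}(1+t)^{5/6}.
\end{equation}
Put $t_k=2^k-1$ and $G(t)=\Theta(2Y+2vt,t)$. By \eqref{amgm}, Lemma~\ref{convex} applies to $G$ on each $[t_k,t_{k+2}]$ with $\cE=\cE(Y,v)$. The mean slopes $m_k$ of $G$ on $[t_k,t_{k+1}]$ thus satisfy $m_{k+1}\ge m_k-C\cE2^{-k/6}$. Since $0\le G\le I=o(t)$, we have $m_k\to0$, and so $m_k\lesssim\cE2^{-k/6}$. Summing, and using Lemma~\ref{convex} between the $t_k$, we obtain
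\[
(Y+vt)\int_{3Y+3vt}^\infty\en\,dx\le G(t)\lesssim e^{-Y}+\cE(Y,v)(1+t)^{5/6}.
\]
Hence $\cE(3Y,3v)\lesssim e^{-Y}+(Yv^5)^{-1/6}\cE(Y,v)$. Iterate this $6N$ times, starting from $\cE\lesssim1$.
\end{proof}

When $\int_x^\infty\en$ is small, $U$ is near the vacuum $0$ on $[x,\infty)$. There $\en$ is comparable with $U_t^2+U_x^2+U^2$, and $\sup U^2\lesssim\int_x^\infty\en$.

\subsection{Exponential decay in cones}

The next step uses weights of Gaussian type. Related convexity estimates for Schr\"odinger equations appear in \cite{EKPV}.

\begin{lemma}\label{expo}
For each $v\in(0,1)$ there are $\beta,R>0$ with $\sup_{t\ge0}\int_{vt+R}^\infty e^{2\beta x}\en\,dx<\infty$.
\end{lemma}

\begin{proof}
Let $\xi=x-vt/2-R_0$, with $R_0$ large, and $\Omega=\{t>0,\ \xi>0\}$. By Lemma~\ref{poly}, $U$ is small on $\Omega$, $|U|+q\lesssim x^{-2}$ there, and $\iint_\Omega x^N\en<\infty$ for all $N$. For integers $n\ge3$ put
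\[
r=\xi^2/x,\qquad \Gamma=r^n,
\]
and extend $\Gamma$ by zero to $\xi\le0$. Below, constants do not depend on $n$ and integrals are over $\Omega$. For derivatives of order $1\le k\le4$ we have $|\partial^k\log r|\lesssim\xi^{-k}$ and $|\partial^k\Gamma|\lesssim(n/\xi)^k\Gamma$. Integration by parts produces boundary terms only at $t=0$. These are bounded by $Cn^3\int_1^\infty x^n\en(x,0)\,dx\le(Cn)^n$, and we denote any such term by $B_n$.

Multiply the two laws \eqref{laws} by $\Gamma_t$ and $\Gamma_x$, add, integrate, and use \eqref{virial}. With $\nabla=(\partial_t,\partial_x)$ and $\mathbf w=(U_t,-U_x)$, the result is
\begin{equation}\label{mult}
\iint\nabla^2\Gamma(\mathbf w,\mathbf w)=\iint\Box\Gamma\,\Lambda-\iint h\,\mathbf w\cdot\nabla\Gamma+B_n
=\frac14\iint\Box^2\Gamma\,U^2+\cO\Big(\iint\frac{n^2}{r}\frac{\Gamma}{x^2}\en\Big)+B_n .
\end{equation}
Let $\cD=(\log r)_t\partial_t-(\log r)_x\partial_x$, $a_1=\mathbf w\cdot\nabla\xi/\xi$ and $a_2=\mathbf w\cdot\nabla x/x$. Then $\cD U=2a_1-a_2$, and direct differentiation gives
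\[
\nabla^2\Gamma(\mathbf w,\mathbf w)=n(n-2)\Gamma(\cD U)^2+n\Gamma(6a_1^2-8a_1a_2+3a_2^2).
\]
The last quadratic form is positive definite. Since $v\ne0$ and $\xi\le x$, it is at least $C^{-1}x^{-2}|\nabla U|^2$.

Put $\omega=\cD\log r=\cO(\xi^{-2})$, so that $\cD\Gamma=n\omega\Gamma$. Expanding $\iint\Gamma(\cD U+n\omega U/2)^2\ge0$ and integrating the cross term by parts gives
\[
\iint\Gamma(\cD U)^2\ge\iint\big(\tfrac14n^2\omega^2-Cn\xi^{-4}\big)\Gamma U^2+B_n .
\]
On the other hand $\Box^2\Gamma=(n^4\omega^2+\cO(n^3\xi^{-4}))\Gamma$. The terms of order $n^4$ in \eqref{mult} therefore cancel. As $\xi^4=r^2x^2$, we are left with
\begin{equation}\label{grad}
\iint\frac\Gamma{x^2}|\nabla U|^2\le C\iint\Big(\frac nr+\frac{n^2}{r^2}\Big)\frac\Gamma{x^2}\en+(Cn)^n .
\end{equation}
Next multiply \eqref{eq} by $\Gamma x^{-2}U$. Since $(1-q)UW'(U)\ge U^2/2$ on $\Omega$,
\[
\frac12\iint\frac\Gamma{x^2}U^2\le\iint\frac\Gamma{x^2}U_t^2+\frac12\iint\big|\Box(\Gamma x^{-2})\big|U^2+B_n .
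\]
Here $|\Box(\Gamma x^{-2})|\lesssim n^2r^{-2}\Gamma x^{-2}$. So \eqref{grad} also holds with $\en$ in place of $|\nabla U|^2$.

For a large constant $C_2$, the part of the right hand side where $r\ge C_2n$ can be absorbed on the left. The rest is at most $(Cn)^n$. Thus $\iint r^nx^{-2}\en\le(Cn)^n$, and summing the exponential series gives $\iint e^{r/C}x^{-2}\en<\infty$ for some $C$. Finally, $r\ge x/4$ when $x\ge vt+2R_0$. The local energy inequality over unit time intervals converts this integrated bound into the stated one.
\end{proof}

\subsection{The Laplace transform of the future}

Let $\chi$ be smooth, with $\chi=0$ for $x\le0$ and $\chi=1$ for $x\ge1$. Then $z=\chi U$ solves
\[
z_{tt}-z_{xx}+z=F:=\chi\big(U-(1-q)W'(U)\big)-2\chi'U_x-\chi''U .
\]
The source $F$ is bounded in $L^2(0,1)$, and $|F|\lesssim z^2+e^{-2x}|z|$ for $x\ge1$. Write $\tilde z(\zeta,t)=\int e^{\zeta x}z\,dx$. If $0<\re\zeta<4/5$ and $s^2=\zeta^2-1$, then
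\begin{equation}\label{ode}
y_\pm:=\tilde z_t\pm s\tilde z\qquad\text{satisfy}\qquad \dot y_\pm=\pm sy_\pm+\tilde F .
\end{equation}

\begin{lemma}\label{future}
For $0<b\le1$ we have $\int_0^\infty e^{-bt}\|e^{3x/2}F\|\,dt\le\exp(Cb^{-11})$. Moreover, if $0<\re\zeta<4/5$, $s^2=\zeta^2-1$ and $\re s>0$, then
\begin{equation}\label{rel}
y_+(\zeta,0)=-\int_0^\infty e^{-st}\tilde F(\zeta,t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
N(a,b)=\sup_{t\ge0}e^{-bt}\big(\|e^{ax}z\|_{H^1}+\|e^{ax}z_t\|\big).
\]
Fix $v\in(0,1)$. Call $\beta\in(0,4/5]$ \emph{admissible} if $N(a,b)<\infty$ whenever $0<a<\beta$ and $b>va$. Some $\beta$ is admissible, by Lemma~\ref{expo} and the bounds on $E$ and $\sup|U|$. We claim that $\beta'=\min(2\beta,4/5)$ is then admissible too.

The pointwise bound on $F$ gives $\int_0^\infty e^{-bt}\|e^{ax}F\|\,dt<\infty$ for $0<a<2\beta$ and $b>va$. Let $\mathcal M_\beta$ be the part of the curve $s^2=\zeta^2-1$ on which $0<\re\zeta<\beta$ and $\re s>v\re\zeta$. On $\mathcal M_\beta$ we have $e^{-st}y_+\to0$ as $t\to\infty$, so \eqref{rel} holds there. Both sides of \eqref{rel} are holomorphic on $\mathcal M_{\beta'}$. With $\zeta=\cosh(p+i\varphi)$ and $s=\sinh(p+i\varphi)$,
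\[
\mathcal M_{\beta'}=\{\tanh p>v,\ \arccos(\beta'/\cosh p)<|\varphi|<\pi/2\}.
\]
This set has two components, and each of them meets $\mathcal M_\beta$. So \eqref{rel} holds on $\mathcal M_{\beta'}$.

Now let $0<a<\beta'$, $b>va$ and $\zeta=a+ik$, and take $\re s\ge0$. As in \cite{KPV}, the direction of integration will depend on $k$. If $\re s>b$, then \eqref{rel} gives $y_+(t)=-\int_t^\infty e^{s(t-\tau)}\tilde F\,d\tau$. Otherwise, and always for $y_-$, we integrate \eqref{ode} from $t=0$. In every case
\[
e^{-bt}|y_\pm(t)|\le|y_\pm(0)|+\int_0^\infty e^{-b\tau}|\tilde F|\,d\tau .
\]
Since $|s|$ is comparable with $1+|k|$, Plancherel's theorem and Minkowski's inequality give
\begin{equation}\label{N}
N(a,b)\le C\Big(1+\int_0^\infty e^{-bt}\|e^{ax}F\|\,dt\Big),
\end{equation}
with $C$ independent of $b$ and $v$. This proves the claim. After finitely many steps $4/5$ is admissible. As $v$ is arbitrary, \eqref{rel} follows, and both sides of \eqref{N} are finite for all $0<a<4/5$ and $b>0$.

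To make the bound quantitative, take $a=3/4$ and split $F$ at $x=Y+bt$, where $Y=C_3b^{-11}$. The region to the left contributes at most $Ce^{Y}b^{-2}$ to \eqref{N}. To the right, Lemma~\ref{poly} applied to $\cE(Y+bt/2,b/2)$ gives $|z|+e^{-2x}\lesssim b^{-10}(Y+bt)^{-2}$. That region therefore contributes at most $Cb^{-11}Y^{-1}N(3/4,b)$, which is absorbed if $C_3$ is large. Hence $N(3/4,b)\le\exp(Cb^{-11})$. The first assertion follows, since $\|e^{3x/2}F\|\lesssim e^{bt/2}(1+N(3/4,b/4))^2$.
\end{proof}

\subsection{Matching with the past}

\begin{proof}[Proof of Theorem~\ref{thrad}]
For $|s|<1$ let $\zeta(s)=\sqrt{1+s^2}$, so that $\re\zeta>0$ and $|\zeta|<\sqrt2<3/2$. By Lemma~\ref{future}, the function
\[
\Xi_+(s)=-\int_0^\infty e^{-st}\tilde F(\zeta(s),t)\,dt
\]
is holomorphic for $\re s>0$, and $|\Xi_+(s)|\le\exp(C(\re s)^{-11})$.

On the cone $|\arg(-t)|\le\vartheta$, Theorem~\ref{thU} gives $U=e^Xj+\cO((1+|t|)^{-3/2})$ in $H^1_+(0,\infty)$. Hence, uniformly for $|\zeta|\le\sqrt2$,
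\begin{equation}\label{past}
\tilde F(\zeta,t)=e^{X(t)}k_0(\zeta)+\cO\big((1+|t|)^{-3/2}\big),\qquad k_0(\zeta)=\int e^{\zeta x}(-\partial_x^2+1)(\chi j)\,dx .
\end{equation}
The function $j$ is non-zero because $e^{-x}\notin L^2$. It solves $Hj=0$ and decays at $+\infty$, so it is a non-zero multiple of the Jost solution asymptotic to $e^{-x}$. Therefore $k_0(1)=\lim_{x\to\infty}e^x(j-j')\ne0$. Define
\[
\Xi_-(s)=\int_{-\infty}^0e^{-st}\tilde F(\zeta(s),t)\,dt,\qquad \re s<0 .
\]
Rotating the ray of integration within the cone continues $\Xi_-$ to $0<|s|<1$, $|\arg s|>\pi/48$. Since $e^{X}\sim-1/(\kappa t)$, \eqref{past} gives
\begin{equation}\label{log}
|\Xi_-(s)|\lesssim\log(2/|s|)\quad\text{for }|\arg s|\ge\pi/24,\qquad |\Xi_-(s)|\to\infty\quad\text{as }s\uparrow0 .
\end{equation}

If $\re\zeta(s)<4/5$, integrating \eqref{ode} along the rotated ray shows that $\Xi_-(s)=y_+(\zeta(s),0)$. By \eqref{rel}, $\Xi_+$ and $\Xi_-$ thus agree near $\pm i$ in the two sectors $\pi/48<\pm\arg s<\pi/2$ where both are defined. So they agree throughout these sectors, and together they define a single holomorphic function $\Xi$ on $0<|s|<1$.

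The sector $|\arg s|\le\pi/24$ has opening $\pi/12$, and in it $|\Xi|\le\exp(C|s|^{-11})$. By \eqref{log}, $s\Xi(s)$ is bounded on its sides. As $11<12$, the Phragm\'en--Lindel\"of principle shows that $s\Xi(s)$ is bounded near $0$. Thus $\Xi$ has at worst a simple pole at $0$. The first part of \eqref{log} excludes a pole, and the second excludes a removable singularity. This contradiction shows that $I(t)$ is not $o(t)$. The limit exists by Theorem~\ref{thout}, so it is positive.
\end{proof}

\section{Persistence of capture for slow fronts}\label{s:slow}

By Theorem~\ref{thrad}, the right hand side of the second inequality in Theorem~\ref{thout} is positive for $U$ when $T$ is large. It depends continuously on the data. So there is $\eta>0$ such that all solutions starting near $(U,U_t)(0)$ satisfy $E\le M+\eta$, and $\frac12\|u_t\|^2\ge2\eta$ for $t\ge T$. These solutions satisfy \eqref{captured}. Taking all time translates, we obtain \emph{an open set $\mathcal U$ of captured states that contains the orbit of $U$}.

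It remains to show that slow fronts enter $\mathcal U$. We use modulation, with the localised momentum corrections of Jendrej, Kowalczyk and Lawrie \cite{JKL}.

\subsection{Modulation estimates}

For large negative real $t$, we use $X$ as a parameter along $U$ and write $U=K_X+G(X)$ and $\dot X=\nu(X)$. From now on, primes on functions of $X$ denote $\partial_X$. Theorem~\ref{thU} and Cauchy's estimates give
\[
\nu\sim\nu'\sim\kappa e^X\quad(X\to-\infty),\qquad \|\partial_X^kG\|_{H^1}+|\partial_X^k\nu|\lesssim e^X\quad(0\le k\le3).
\]
For small $c\ge0$ define
\[
\Psi=K(\gamma(\cdot-X))+G(X),\qquad \sigma=\sqrt{c^2+\nu^2},\qquad \cR=\sigma^2\Psi''+\nu\nu'\Psi'+\nabla V(\Psi),
\]
where $\nabla V(\phi)=-\phi_{xx}+(1-q)W'(\phi)$. When $c=0$ we have $\cR=0$, because $U$ is a solution. For $c>0$, subtract this identity and use the equation of the travelling front. Since $|K(\gamma x)-K(x)|\lesssim c^2e^{-x/2}$, and this difference is $\cO(c^2)$ in every $H^k$, with the same bounds for its derivative, we find
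\[
\|\cR\|+\|\cR'\|\lesssim c^2e^{X/2},\qquad\text{and so}\qquad \|\nabla V(\Psi)\|+\|(\nabla V(\Psi))'\|\lesssim\sigma^2 .
\]

Fix a small $\epsilon>0$. Choose a smooth $0\le\chi\le1$, equal to $1$ near $-\infty$, with $|\chi_x|+\chi q\le\epsilon$. Then take $R$ large and $c$ small, so that for $X\le-R$,
\begin{equation}\label{small}
\sigma+e^{X/2}+|\nu'/\nu-1|+\|(1-q)\Psi'+\chi\Psi_x\|\le\epsilon .
\end{equation}
The constants below do not depend on $\epsilon$, $R$ or $c$.

By the implicit function theorem, a solution near the curve $\Psi$ can be written as $u=\Psi(X(t))+w$, with $\la w,\Psi'\ra=0$ and $X\in C^2$. We use this while $X\le-R$. Put
\[
n=\|w\|_{H^1}+\|w_t\|,\quad a=\ddot X-\nu\nu',\quad D=\dot X^2-\sigma^2,\quad Q=W'(\Psi+w)-W'(\Psi)-W''(\Psi)w .
\]
Then $\|Q\|\lesssim n^2$, $\la w_t,\Psi'\ra=-\dot X\la w,\Psi''\ra$ and
\begin{equation}\label{weq}
w_{tt}+\nabla V(\Psi+w)-\nabla V(\Psi)=-a\Psi'-D\Psi''-\cR .
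\end{equation}
Define
\[
\cH_0=\tfrac12\|w_t\|^2+V(\Psi+w)-V(\Psi)-\la\nabla V(\Psi),w\ra,\qquad \cP=\int\chi w_tw_x,\qquad \cH=\cH_0+\dot X\cP .
\]
For small $n$ and $\dot X$, both $\cH_0$ and $\cH$ are comparable with $n^2$. To see this, localise with the cutoffs $\chi_1,\chi_2$ of Appendix~\ref{app}. Use \eqref{H} near the well, and the coercivity of $-\partial_x^2+W''(K)$ on $(K')^\perp$ near the front.

The function $\frac12\sigma^2\|\Psi'\|^2+V(\Psi)$ has derivative $\la\cR,\Psi'\ra$ and tends to $\gamma M$ as $X\to-\infty$. Expanding the energy therefore gives
\begin{equation}\label{energy}
E-\gamma M=\tfrac12D\|\Psi'\|^2+\cH_0+\cO\big((\sigma^2+\dot X^2)n+c^2e^{X/2}\big).
\end{equation}

Suppose now that $|\dot X|+n\lesssim\sigma$. Pair \eqref{weq} with $\Psi'$ and differentiate $\la w,\Psi'\ra=0$ twice. Since $\|\Psi'\|^2-M$ and $\la\Psi'',\Psi'\ra$ are $\cO(\sigma)$, we obtain $|a|\lesssim\sigma n+|D|+c^2e^{X/2}$ and
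\begin{equation}\label{a}
Ma=2\dot X\la w_t,\Psi''\ra-\la(1-q)\Psi',Q\ra+\cO(\sigma^3+c^2e^{X/2}).
\end{equation}
Equation \eqref{weq} and integration by parts also give
\begin{equation}\label{P}
\begin{split}
\dot\cP&=\la\chi\Psi_x,Q\ra+\cO\big(\epsilon n^2+(|a|+|D|+\|\cR\|)n\big),\\
\dot\cH_0&=\dot X\la(1-q)\Psi',Q\ra+\cO\big((\sigma|a|+|D|+\|\cR\|)n\big).
\end{split}
\end{equation}
By \eqref{small}, the leading terms nearly cancel in $\dot\cH$, and $|\dot\cH|\lesssim\epsilon\sigma n^2+(|D|+c^2e^{X/2})n$. We eliminate $D$ using \eqref{energy}. For $\epsilon$ small enough, the conclusion is
\begin{equation}\label{gronwall}
\frac{d\cH}{dX}\le\frac12\cH+\frac C\sigma\big(|E-\gamma M|+c^2e^{X/2}\big)\sqrt\cH
\qquad\text{if}\quad n\le\epsilon^{1/3}\sigma,\quad \frac\sigma2\le\dot X\le2\sigma .
\end{equation}

\subsection{Travelling fronts}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $\iota=e^{-L/2}\le c^6$. At $t=0$ we have $|X+L|+|\dot X-c|+n+|E-\gamma M|\lesssim\iota$, so the conditions in \eqref{gronwall} hold strictly. As long as they hold and $X\le-R$, Gronwall's inequality and $\sigma\ge c$ give
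\[
n\lesssim e^{L/4}\iota/c+ce^{X/2}\le c^2+ce^{X/2}\lesssim\epsilon c .
\]
Then \eqref{energy} gives $|D|\lesssim\epsilon c\sigma$. These bounds improve the conditions in \eqref{gronwall}, which therefore hold until $X=-R$. That point is reached, because $\dot X\ge c/2$. There $n+|\dot X-\nu|\lesssim c$, so $(u,u_t)$ is within $\cO(c)$ of the state of $U$ with $X=-R$. It lies in $\mathcal U$ if $c$ is small.
\end{proof}

\subsection{General slow fronts}

In this subsection $c=0$, so $\sigma=\nu$.

\begin{lemma}\label{unique}
Suppose that $E\le M$, and that for all $t\le0$ the decomposition holds with $X\le-R$ and with $n$ and $\dot X$ small. Then $u$ is a time translate of $U$.
\end{lemma}

\begin{proof}
By \eqref{energy}, $n\lesssim\nu$ and $|\dot X|\le(1+C\epsilon)\nu$. Let
\[
\varpi=M\dot X-2\dot X\la w,\Psi''\ra-\cP=M\dot X+\cO(\nu^2).
\]
From \eqref{small}, \eqref{a} and \eqref{P} we get $\dot\varpi=(1+\cO(\epsilon))M\nu^2$. Since $\varpi$ is bounded, $\int_{-\infty}^0\nu^2\,dt<\infty$. Since $\dot X$ is bounded, it follows that $X\to-\infty$ and $\varpi\to0$ as $t\to-\infty$, and that $E=M$.

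Next, $\dot\nu=\nu'\dot X\le(1+C\epsilon)\dot\varpi/M$. Integrating from $-\infty$ gives $\dot X\ge(1-C\epsilon)\nu$. Then \eqref{energy} gives $n^2\lesssim\epsilon\nu^2$, so \eqref{gronwall} applies and $e^{-X/2}\cH$ is non-increasing. This quantity is non-negative and tends to zero as $t\to-\infty$. Hence $w=0$, and $\dot X=\nu$ by \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
By \eqref{energy}, $\dot X^2+n^2\lesssim(E-M)_++\nu^2$. So the decomposition persists until $X=-R$. Choose $R$ large in terms of $r$. If $L_0$ is large and $X$ never reaches $-R$, the second alternative holds.

If (b) fails, there is thus a sequence of uncaptured solutions $u^k$, with $E(u^k)\to M$ and $X^k(0)\to-\infty$, which first reach $X=-R$ at times $t_k$. Since $\dot X^k$ is bounded, $t_k\to\infty$. Along a subsequence, the states at $t_k$ converge weakly. By weak continuity of the flow and weak lower semicontinuity of $E$, the solution starting from the limit satisfies the hypotheses of Lemma~\ref{unique}. The limit therefore lies on the orbit of $U$ and has energy $M$.

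The term $\int qW(u^k)$ converges to its value at the limit. As the total energies converge, so does each of the lower semicontinuous terms $\|u^k_t\|^2$, $\|u^k_x\|^2$ and $\int W(u^k)$. The vacua are non-degenerate, so the convergence is strong. Hence $u^k$ enters $\mathcal U$ for large $k$, which is a contradiction.
\end{proof}

\section{Discussion}\label{s:disc}

We have shown that every well satisfying (Q) has a positive capture speed. In particular, the reflection windows seen in simulations cannot accumulate at speed zero. An open set of incoming states is trapped for all time. Conservation of volume prevents such trapping in a bounded region of a finite dimensional Hamiltonian model, so the radiation is essential.

The argument gives no value for $c_*$, because Theorem~\ref{thrad} is proved by contradiction. It also does not show that a captured front converges locally to one of the stationary fronts of \cite{DDKS,BDL}. For that one would have to exclude localised oscillations of the pinned front, and these have no parabolic past to which \eqref{log} could be applied. The existence of reflection windows is a further question that we do not address.

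For the coupled system \eqref{coupled} we have treated in-phase solutions only. Beyond the pitchfork bifurcation of \cite{BDL}, it would be interesting to know whether a slightly asymmetric pair of slow fronts is captured and then settles on one of the bifurcating stationary fronts.

\appendix
\section{The linear equation in a sector}\label{app}

Here we prove Lemma~\ref{lin}. For large $T$, $\re X$ is large and negative, and $|\im X|$ stays below a constant less than $\pi/2$. We first show that, uniformly in such $X$,
\begin{equation}\label{res}
\|(\cL_X+\lambda)^{-1}\|_{L^2_+\to L^2_+}\le C(1+|\lambda|)^{-1}\qquad\text{for }\re\lambda\ge0 .
\end{equation}

We begin on $L^2$. For large $|\lambda|$ the bound follows by a Neumann series, so let $\lambda$ be bounded. Put $\cL^0_X=\cL_X+q$. Both $\cL^0_X+\lambda$ and $\cL_X+\lambda$ are Fredholm of index zero, since their potentials have positive limits at $\pm\infty$. Suppose $(\cL^0_X+\lambda)\phi=0$. Pairing with $Z$ gives $(1+\lambda)\la\phi,Z\ra=0$, so $\phi''=(W''(K_X)+\lambda)\phi$. Continue $\phi$ into the strip and apply Gronwall's inequality on vertical segments. This shows that $\phi(\cdot+X)$ is an $L^2$ solution of $(-\partial_x^2+W''(K)+\lambda)\phi=0$ on $\R$. The operator $-\partial_x^2+W''(K)$ is non-negative with kernel spanned by $K'$. So $\phi$ is a multiple of $Z$, and $\la\phi,Z\ra=0$ forces $\phi=0$. By translation invariance and compactness, $(\cL^0_X+\lambda)^{-1}$ is uniformly bounded.

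Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ for $x\le\frac34\re X$, $\chi_1=0$ for $x\ge\frac14\re X$, and derivatives of size $\cO(1/|\re X|)$. Then
\[
\chi_1(\cL^0_X+\lambda)^{-1}\chi_1+\chi_2(H+\lambda)^{-1}\chi_2
\]
is a right inverse of $\cL_X+\lambda$ up to an error $\cO(1/|\re X|)$. This proves the bound on $L^2$.

The free resolvent $(-\partial_x^2+1+\lambda)^{-1}$ obeys the bound in \eqref{res}, because $\re\sqrt{1+\lambda}\ge1>4/5$. The operator $\cL_X+\partial_x^2-1$ is uniformly bounded from $L^2$ to $L^2_+$. The resolvent identity now gives \eqref{res}.

By \eqref{res}, $\cL_X$ is invertible and sectorial of angle less than $\pi/2$. So $B_X=\cL_X^{1/2}$ is invertible and sectorial of angle less than $\pi/4$, and $-B_X$ generates a holomorphic semigroup \cite{Haase}. For $\tau=re^{\pm i\vartheta}$ we have $|\arg(\mp i\tau)|=\pi/48$. The Dunford integral shows that $e^{\pm i\tau B_X}$ is holomorphic in $X$, and that on $L^2_+$
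\[
\|B_X^ke^{\pm i\tau B_X}\|\le Cr^{-\max(k,0)}e^{-r/C},\qquad k=-1,0,1 .
\]
Put $\mathcal K_\pm(\tau,X)=(\pm2iB_X)^{-1}e^{\pm i\tau B_X}$. Interpolating between the bounds for $\mathcal K_\pm$ and $\cL_X\mathcal K_\pm$ gives $\|\mathcal K_\pm\|_{L^2_+\to H^1_+}\le Cr^{-1/2}e^{-r/C}$. Define
\[
g(t)=\sum_\pm\int_0^{\infty e^{\pm i\vartheta}}\mathcal K_\pm(\tau,X(t-\tau))F(t-\tau)\,d\tau .
\]
On these rays $t-\tau\in\Sigma$ and $|t-\tau|\gtrsim|t|$, so each integral is holomorphic. Differentiating each one in the direction of its own ray gives
\begin{align*}
g_t&=\frac12\sum_\pm\int e^{\pm i\tau B_{X(t-\tau)}}F(t-\tau)\,d\tau,\\
g_{tt}+\cL_{X(t)}g&=F+\sum_\pm\int\big(\cL_{X(t)}-\cL_{X(t-\tau)}\big)\mathcal K_\pm(\tau,X(t-\tau))F(t-\tau)\,d\tau,
\end{align*}
the second identity holding in distributions in $x$. Thus $g$ satisfies the estimate of the lemma. Since $\|\cL_{X(t)}-\cL_{X(t-\tau)}\|\lesssim|\tau|/T$, the last sum defines an operator of norm $\cO(1/T)$ on the space of sources $F$. A Neumann series removes it. Every step is holomorphic in $y$ and respects conjugation. \qed

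\end{document}
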